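\documentclass{amsproc}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Question}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title[Cone structures without a length bound]{Hyperbolic Cone Structures
without a Length Bound, and a Question of Thurston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of hyperbolic cone-manifolds of a fixed topological type
$(M,\Sigma)$, with cone angles at most $2\pi$ and with no assumption on the
length of $\Sigma$. Either the sequence collapses and $M$ is a graph manifold,
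or a subsequence converges to a three dimensional Alexandrov space of finite
volume which is hyperbolic outside a closed set of measure zero. When $\Sigma$
is a knot, this set has dimension at most one. We then give a negative answer to
a question of Thurston: every closed orientable hyperbolic $3$-manifold contains
simple closed geodesics along which the cone angle cannot be deformed from
$2\pi$ to $0$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, orientable $3$-manifold and let
$\Sigma=\Sigma_1\sqcup\ldots\sqcup\Sigma_l$ be a nonempty link in $M$. A
\textit{hyperbolic cone-manifold} of topological type $(M,\Sigma)$ is $M$ with a
length metric which is hyperbolic on $M-\Sigma$ and has the form
\[
dr^2+\Big(\frac{\alpha_j}{2\pi}\Big)^2\sinh^2 r\,d\theta^2+\cosh^2 r\,dz^2,
\qquad\theta\in\mathbb{R}/2\pi\mathbb{Z},
\]
near $\Sigma_j$. The \textit{cone angles} $\alpha_j$ will always belong to
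$(0,2\pi]$. We write $\LL_X(\Sigma_j)$ for the length of $\Sigma_j$ in a
cone-manifold $X$, and $r_{inj}$ for the injectivity radius of $X-\Sigma$.

\begin{definition}
A sequence $M_i$ of hyperbolic cone-manifolds of type $(M,\Sigma)$ collapses if
the supremum of $r_{inj}$ over $M_i-\Sigma$ tends to zero.
\end{definition}

The following question of Thurston, recorded in \cite{Bar1,Bar2}, is a main
reason for studying such sequences.

\begin{problem}\label{question}
Let $\Sigma$ be a simple closed geodesic in a closed orientable hyperbolic
$3$-manifold $M$. Is there a path $M_\alpha$ of hyperbolic cone-manifolds of type
$(M,\Sigma)$, parametrized by the cone angle, which starts from $M$ at
$\alpha=2\pi$ and reaches the complete structure on $M-\Sigma$ at $\alpha=0$?
\end{problem}

Hodgson and Kerckhoff showed that the path can be started \cite{HK1}, and that it
exists when $\Sigma$ is short \cite{HK2}. Bromberg \cite{Bro} treated long
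geodesics with very large tubes. Kojima \cite{Koj} proved that cone angles not
exceeding $\pi$ can be decreased to zero. Yoshida \cite{Yos} found a link in
$T^2\times I$ whose components collide while cone angles decrease. In his example
the angles are unequal and none can be $2\pi$, so Question \ref{question} was
left open. For general cone angles, Barreto proved the following.

\begin{theorem}[\cite{Bar1,Bar2}]\label{barreto}
Assume that $M$ is irreducible and that $\sup_i\LL_{M_i}(\Sigma)<\infty$. If
$M_i$ collapses, then $M$ is Seifert fibered or $Sol$. If not, a pointed
subsequence converges to a three dimensional Alexandrov space, hyperbolic and of
finite volume off finitely many quasi-geodesics. This space is compact exactly
when the cone angles of the subsequence stay away from zero.
\end{theorem}

Our first result removes both hypotheses.

\begin{theorem}\label{main}
Let $M_i$ be any sequence of hyperbolic cone-manifolds of type $(M,\Sigma)$. Then
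one of the following holds, with a constant $C=C(M,\Sigma)$.
\begin{enumerate}
\item[$i.$] The sequence collapses, $\Vol(M_i)\to0$, and $M$ is a graph manifold.
\item[$ii.$] The sequence does not collapse, and a pointed subsequence, whose
cone angles converge, tends to a three dimensional Alexandrov space $Z$ with
$\Vol(Z)\le C$. The closed set $\Sigma_Z$ of points of $Z$ having no hyperbolic
neighborhood satisfies
\[
\Vol\big(B_Z(\Sigma_Z,\delta)\big)\le C\delta\qquad(0<\delta\le1).
\]
Thus $Z-\Sigma_Z$ is a hyperbolic manifold of finite volume, dense and of full
measure in $Z$. If $Z$ is compact, it is homeomorphic to $M$. Moreover:
\begin{enumerate}
\item[$a.$] Suppose that the components whose angles tend to $2\pi$, if there are
any, have bounded length. Then $\Sigma_Z$ lies in a locally finite union of
quasi-geodesic segments. If in addition $Z$ is compact, the length of $\Sigma$ is
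bounded along the subsequence.
\item[$b.$] Suppose that in each $M_i$ all components have the same angle, as
when $\Sigma$ is a knot. Then $\Sigma_Z$ has Hausdorff dimension at most $1$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark}
Lengths do become unbounded when a singular cusp opens (see \cite{Por}), and then
the compactness criterion of Theorem \ref{barreto} no longer applies. We do not
know whether ``graph manifold'' can be improved to ``Seifert fibered or $Sol$'',
nor whether the conclusion of $(a)$ always holds.
\end{remark}

In the setting of Question \ref{question}, Barreto ruled out collapse under the
length hypothesis. Theorem \ref{main} rules it out unconditionally (Corollary
\ref{thick}). One would like to go on and exclude every degeneration. Our second
result shows that this is impossible. A \textit{deformation along $\Sigma$} is a
family $M_\alpha$, $\alpha\in(\theta,2\pi]$, of hyperbolic cone-manifolds of type
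$(M,\Sigma)$ and cone angle $\alpha$, with $M_{2\pi}=M$, which is continuous for
the Hausdorff-Gromov distance $d_{HG}$.

\begin{theorem}\label{negative}
Let $M$ be any closed orientable hyperbolic $3$-manifold and let
$\varepsilon>0$. There are infinitely many simple closed geodesics $\Sigma$ in
$M$ such that every deformation $M_\alpha$, $\alpha\in(\theta,2\pi]$, along
$\Sigma$ satisfies
\[
\theta\ge2\pi-\varepsilon,\qquad d_{HG}(M_\alpha,M)<\varepsilon,\qquad
\LL_{M_\alpha}(\Sigma)\le2\LL_M(\Sigma).
\]
In particular, Question \ref{question} has a negative answer in every $M$.
\end{theorem}

\begin{remark}
These deformations stop although they do not collapse and both the length and the
diameter stay bounded. The geodesic $\Sigma$ spends almost all of its length near
a fixed closed geodesic $a$. The remainder follows, once from above and once from
below, the five lines of a pentagram drawn around $a$ in an oblique plane.
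Linking numbers force the pentagram to remain planar, whereas the curvature
created along $a$ would bend it.
\end{remark}

\section{Metric Geometry}

Alexandrov spaces will have curvature at least $-1$; hyperbolic cone-manifolds
are examples. We write $B_Z(A,r)$ for the open $r$-neighborhood of $A\subset Z$.
The \textit{distortion} of a map $h$ is $\sup|d(hx,hy)-d(x,y)|$. We use freely
precompactness, the Bishop--Gromov inequality, monotonicity of comparison angles,
non-branching of geodesics, and convergence of volume when the dimension does not
drop \cite{BGP,BBI}. We also need three facts about a convergent sequence
$X_n\to Z$ in which all spaces have dimension $3$.

\begin{enumerate}
\item[(F1)] Call $z\in Z$ \textit{strained} if it is $(3,\lambda)$-strained, for
a small universal $\lambda$. If $z$ is strained and $x_n\to z$, distance
functions give uniformly bilipschitz homeomorphisms from small neighborhoods of
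the $x_n$, and of $z$, onto a fixed Euclidean ball. If the $X_n$ are manifolds
without boundary, the points of $Z$ which are not strained form a set of
Hausdorff dimension at most $1$ \cite{BGP}.
\item[(F2)] If $Z$ is compact, then for large $n$ there are homeomorphisms
$X_n\to Z$ whose distortion tends to zero (Perelman; see \cite{Kap}).
\item[(F3)] A \textit{quasi-geodesic} is a unit speed curve $c$ such that
$f=\cosh d(p,c(\cdot))$ satisfies $f''\le f$ for every point $p$. Local
geodesics, in particular the singular curves of a cone-manifold, are
quasi-geodesics. A limit of quasi-geodesics of the $X_n$ is a quasi-geodesic of
$Z$. In a Riemannian region, quasi-geodesics are geodesics \cite[\S5]{Pet1}.
\end{enumerate}

\begin{lemma}\label{shadow}
Let $M$ be a closed hyperbolic $3$-manifold. For every $\kappa>0$ there is
$\kappa'>0$ with the following property. Let $h:X\to M$ be a homeomorphism of
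distortion at most $\kappa'$ from an Alexandrov space, let $c:\mathbb{R}\to X$ be
a unit speed local geodesic, and let $\tilde c$ be a lift of $h\circ c$ to $\HH$.
Then there is a unit speed geodesic $\ell$ such that the orthogonal projection
$\ell(\sigma(s))$ of $\tilde c(s)$ satisfies
\begin{equation}\label{track}
d\big(\tilde c(s),\ell(\sigma(s))\big)\le\kappa,\qquad
|\sigma(s+u)-\sigma(s)-u|\le\kappa\quad(0\le u\le1).
\end{equation}
\end{lemma}

\begin{proof}
By (F3) and compactness, if $\kappa'$ is small, the restriction of $\tilde c$ to
any interval of length $2$ is as close as we wish to a unit speed geodesic. The
points $\tilde c(j)$, $j\in\mathbb{Z}$, are then the vertices of a broken
geodesic with sides close to $1$ and angles close to $\pi$. In $\HH$, such a
broken geodesic is uniformly close to a line.
\end{proof}

\section{Sequences of Hyperbolic Cone-Manifolds}

Three estimates replace the length hypothesis. We prove them first and then
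deduce Theorem \ref{main}. The letter $C$ denotes constants which may change from
line to line.

\subsection{Preliminary results}

The first estimate uses the straightening of Gromov and Thurston, in the branched
cover considered by Soma \cite{Som}. Controlling volume by the area of a
straightened $2$-complex is in the spirit of Cooper \cite{Coo}.

\begin{proposition}\label{thin}
Suppose that $M$ has a triangulation with $\tau$ tetrahedra in which $\Sigma$ is
a subcomplex. For every hyperbolic cone-manifold $X$ of type $(M,\Sigma)$ and
every $\delta\in(0,1]$,
\[
\Vol(X)\le C\tau,\qquad
\Vol\{x\in X-\Sigma\;;\;r_{inj}(x)<\delta\}\le C\tau\delta,
\]
where $C$ is universal.
\end{proposition}

\begin{proof}
The manifold $M-\Sigma$ has a complete hyperbolic structure of finite volume
\cite{Koj}. Hence $G=\pi_1(M-\Sigma)$ is torsion free and meridians are
nontrivial. Let $\hat X$ be the metric completion of the universal cover of
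$X-\Sigma$. It is simply connected and locally modeled on the infinite cyclic
branched cover of $\HH$ along a line, so it is $CAT(-1)$ (see \cite{Som}). By the
volume of a subset of $\hat X$ we mean the volume of its projection to $X$. A
ball of bounded radius $r$ has volume at most $Cr^3$.

Lift the triangulation to $\hat X$, and define a $G$-equivariant map
$F:\hat X\to\hat X$ as follows. Vertices are fixed and edges go to geodesics. The
image of a face is given by a $1$-Lipschitz map $\varphi:T\to\hat X$ from the
solid comparison triangle $T\subset\mathbb{H}^2$ which is isometric on each side;
such a map exists by Reshetnyak's majorization theorem \cite{Res}. On a
tetrahedron $\Delta$, let $F$ be the geodesic cone over $F|_{\partial\Delta}$
from some point $v$. The geodesic homotopy from $F$ to the identity is
equivariant. So $F$ induces a map $X\to X$ of degree one.

\medskip\noindent\textbf{Claim 1.} \textit{For almost every $x$ with
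$r_{inj}(x)<\delta$, there are a tetrahedron $\Delta$ and a lift of $x$ which
lies in $F(\Delta)$ and within $3\delta$ of $F(\partial\Delta)$.}

\medskip\noindent\textbf{Proof of Claim 1.} Assume that $x$ is not in the image
of the $2$-skeleton, a null set. Since the degree is one, for some $\Delta$ the
local degree $w$ of $F|_\Delta$ is nonzero at some lift $y$ of $x$. There is an
essential loop of $X-\Sigma$ at $x$ of length less than $3\delta$: a meridian if
$d(x,\Sigma)<\delta$, and a geodesic loop otherwise. Its iterates lift to a path
through points $y,gy,g^2y,\ldots$, where $g\in G$ has infinite order. These
points are uniformly separated, so only finitely many lie in the compact set
$F(\Delta)$. Hence $w(g^ny)\ne0=w(g^{n+1}y)$ for some $n$. The path from $g^ny$
to $g^{n+1}y$ must meet $F(\partial\Delta)$, and $g^ny$ is the required lift.
\hfill$\diamond$

\medskip
Fix a face $\varphi:T\to\hat X$ of $\Delta$. For $E\subset T$ and $A\ge0$, let
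$K(E,A)$ be the set of points on the segments $[\varphi(e),v]$, $e\in E$, at
distance at least $A$ from $\varphi(e)$.

\medskip\noindent\textbf{Claim 2.}
$\Vol K(E,A)\le Ce^{-2A}\operatorname{area}(E)$.

\medskip\noindent\textbf{Proof of Claim 2.} Suppose that $E$ lies in a disc of
small radius $s$. By $CAT(-1)$ comparison, the points at distance between $u$ and
$u+1$ from the base lie within $Cse^{-u}$ of a piece of bounded length of one
segment. They are covered by $Ce^u/s$ balls of radius $Cse^{-u}$, so their volume
is at most $Cs^2e^{-2u}$. Sum over $u=A,A+1,\ldots$, and cover a general $E$ by
small discs.\hfill$\diamond$

\medskip
Since $F$ is onto and $\operatorname{area}(T)\le\pi$, the case $A=0$ gives
$\Vol(X)\le C\tau$. Now put $A=\log(1/\delta)$ and let $o$ be the incenter of
$T$. The set $T-B(o,A)$ has area at most $Ce^{-A}$. By Claim 2, the cone over
this face is contained in $B(\varphi(o),2A)$, apart from a set of volume at most
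$C\delta$.

It remains to bound the volume of the part of $B(\varphi(o),2A)$ lying within
$3\delta$ of a face $\varphi':T'\to\hat X$ of $\Delta$. Choose a maximal
$\delta$-separated set in $\varphi'^{-1}B(\varphi(o),2A+3)$. The discs of radius
$\delta/2$ about its points are disjoint. At most $C\delta^{-2}$ of them are
contained in $T'$. Since $\varphi'$ is isometric on the sides, each of the others
meets one of three segments of length at most $4A+8$. So there are at most
$C(A+1)\delta^{-1}$ of these. The part in question is covered by the balls of
radius $4\delta$ about the images of the chosen points, and its volume is at most
$C(\delta+(A+1)\delta^2)\le C\delta$. Summing over faces and over orbits of
tetrahedra, Claim 1 finishes the proof.
\end{proof}

Let $\omega_X$ be the measure on $X$ which is $(2\pi-\alpha_j)$ times arclength
on each $\Sigma_j$, and zero elsewhere. The next lemma is a consequence of
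Petrunin's theorem \cite{Pet2}: on a complete Riemannian manifold with sectional
curvature at least $-1$, the integral of the scalar curvature over a unit ball is
bounded above in terms of the dimension.

\begin{lemma}\label{mass}
A hyperbolic cone-manifold $X$ is a limit of Riemannian metrics on $M$ with
sectional curvature at least $-2$. Moreover $\omega_X(B_X(x,1))\le C$ for all
$x$, where $C$ is universal.
\end{lemma}

\begin{proof}
Consider a component with $\beta=\alpha_j/2\pi<1$, and a small $\delta>0$.
Replace the tube $r\le\delta$ by
\[
dr^2+f^2d\theta^2+g^2dz^2,\qquad\delta^2\le r\le\delta .
\]
Here $f$ is $\min\{\sinh(r-\delta^2),\beta\sinh r\}$, with its corner rounded so
that $f''\le f$. The function $g$ is $\cosh(r-\delta^2\chi(r/\delta))$, where
$\chi$ is a cutoff equal to $1$ on $[0,1/2]$ and to $0$ near $1$. The new metric
is smooth. Its curvature operator is diagonal, with entries $-f''/f\ge-1$,
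$-g''/g=-1+O(\delta)$ and $-f'g'/fg$. The last one is at least $-1-O(\delta)$,
because $f'/f\le\coth(r-\delta^2)$. As $\delta\to0$ these metrics converge to
$X$, and the measures $(-f''/f)\,d\Vol$ on the tubes converge to $\omega_X$. The
scalar curvature is at least $-12$ everywhere and at least $-2f''/f-8$ on the
tubes. So the bound follows from Petrunin's theorem.
\end{proof}

The third estimate shows that singular curves of small total weight disappear in
the limit, however long they are.

\begin{lemma}\label{erase}
Let $(X_n,x_n)$ be hyperbolic cone-manifolds, of arbitrary types, converging to a
three dimensional space $(Z,z)$. If $z$ is strained and
$\omega_{X_n}(B(x_n,r))\to0$ for some $r>0$, then $z$ has a hyperbolic
neighborhood.
\end{lemma}

\begin{proof}
By (F1), identify a neighborhood of $x_n$ inside $B(x_n,r)$ with a fixed
Euclidean ball $B$. Distance functions can be read in Dirichlet polyhedra, so
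this chart is piecewise analytic and we may use general position. Put
$\omega=\omega_{X_n}$. Constants below do not depend on $n$.

For $o\in B-\Sigma$, let $S_o$ be the set of $x\in B$ such that the Euclidean
segment $[o,x]$ meets $\Sigma$. It is the union of the shadows of the arcs of
$\Sigma\cap B$. Give the shadow of an arc of $\Sigma_j$ the weight
$2\pi-\alpha_j$. The weighted area of $S_o$ is at most
$C\int_B|y-o|^{-1}d\omega(y)$. Averaging over $o$, we find a point $o$ for which
it is at most $C\omega(B)$.

The open set $B-S_o$ is star-shaped, so it has a developing map $\Phi_n$ to
$\HH$, whose image has bounded diameter. The monodromy of $\Phi_n$ across a sheet
of $S_o$ of weight $e$ is the holonomy of a meridian joined to $o$ by a path of
bounded length. It is a rotation of angle $e$ about an axis at bounded distance
from $\Phi_n(o)$. Hence it moves each point of the image by at most $Ce$.

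Let $U_n$ be a metric ball about $x_n$, of fixed radius, so small that minimizing
geodesics between its points stay in $B$. For almost all $x,y\in U_n$, the
geodesic $[x,y]$ misses $\Sigma$ and crosses $S_o$ transversally. Let
$g_1,\ldots,g_m$ be the successive monodromies, and let $N(x,y)$ be the sum of
the corresponding weights. Developing the geodesic gives
$d(x,y)=d(\Phi_nx,g_1\cdots g_m\Phi_ny)$. Therefore
\[
|d(\Phi_nx,\Phi_ny)-d(x,y)|\le\sum_kd(g_k\Phi_ny,\Phi_ny)\le CN(x,y).
\]
Parametrize pairs $(x,y)$ by the initial vector and the length of $[x,y]$; the
Jacobian is bounded above. By invariance of the Liouville measure (Crofton's
formula), $\iint N$ is at most a constant times the weighted area of $S_o$. Thus
\[
\iint_{U_n\times U_n}|d(\Phi_nx,\Phi_ny)-d(x,y)|\,dx\,dy\le C\omega(B)
\longrightarrow0 .
\]

Take finitely many points of a slightly smaller ball $U$ about $z$, and $s>0$.
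The $s$-balls about corresponding points of $U_n$ have volume bounded below. So
we can choose one point in each of them such that $\Phi_n$ preserves all mutual
distances up to $o(1)$. Letting $n\to\infty$ and then $s\to0$, we see that every
finite subset of $U$ embeds isometrically in $\HH$. By a diagonal argument, so
does $U$. The image is open by (F1) and invariance of domain.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Item $(i)$]
If $M_i$ collapses, Proposition \ref{thin} gives $\Vol(M_i)\to0$. By Lemma
\ref{mass}, $M$ has Riemannian metrics with curvature at least $-2$ and
arbitrarily small volume. Shioya and Yamaguchi \cite[Theorem 1.1]{SY} proved that
a closed orientable $3$-manifold with curvature at least $-1$ and volume below a
universal constant is a graph manifold or has finite fundamental group. In the
latter case it is spherical by Perelman's theorem, hence again a graph manifold.
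\end{proof}

\begin{proof}[Proof of Item $(ii)$]
Pass to a subsequence with points $p_i$ at which $r_{inj}$ is bounded below. We
may assume that the cone angles converge, that $(M_i,p_i)$ converges to a space
$Z$, and that $\Sigma$ converges to a closed, possibly empty, set $S\subset Z$.
Then $Z$ has dimension $3$ and $\Vol(Z)\le C$ by Proposition \ref{thin}. If $Z$
is compact, it is homeomorphic to $M$ by (F2).

A point of $Z-S$ is a limit of centers of balls of fixed radius which miss
$\Sigma$. By Bishop--Gromov these balls have volume bounded below, so the
injectivity radius at their centers is bounded below. Hence $\Sigma_Z\subset S$.
Points within $\delta$ of $\Sigma$ have $r_{inj}<\delta$. So Proposition
\ref{thin} and convergence of volume give $\Vol(B_Z(S,\delta))\le C\delta$.

Under the hypothesis of $(a)$, Lemma \ref{mass} bounds the length of
$\Sigma\cap B_{M_i}(p_i,R)$ in terms of $R$, uniformly in $i$. If $Z$ is compact,
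this bounds the whole length. In general, cover each component by consecutive
arcs of length $1$. Boundedly many of them meet $B_{M_i}(p_i,R)$. By (F3) and a
diagonal argument, they converge to a locally finite family of quasi-geodesic
segments covering $S$.

We turn to $(b)$. Let $\alpha_i$ be the common angle. By $(a)$ we may assume that
$\alpha_i\to2\pi$. We claim that
\begin{equation}\label{small}
(2\pi-\alpha_i)\LL_{M_i}(\Sigma)\longrightarrow0 .
\end{equation}
Given this, Lemma \ref{erase} shows that $\Sigma_Z$ contains no strained point,
and (F1) concludes.

To prove \eqref{small}, assume $\alpha_i<2\pi$, and let $\mu_j,\lambda_j$ be a
meridian and a longitude of $\Sigma_j$. In the $SL_2(\mathbb{C})$ character
variety of $M-\Sigma$, let $Y$ be the algebraic set on which all the functions
$\tr^2\mu_j$ have a common value $x$. It contains the characters of lifts of the
holonomies of the $M_i$. Near such a character, the complex lengths of the
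meridians are local coordinates on the character variety \cite{HK1}. So each of
these characters is isolated in its fiber of $x:Y\to\mathbb{C}$. It therefore
lies on an irreducible component of $Y$ which is a point, or a curve on which $x$
is not constant. There are finitely many components, and on each such curve
$\tr\lambda_j$ is algebraic over $\mathbb{C}(x)$. Hence
$|\tr\lambda_j|\le C|x-4|^{-m}$ at our characters, for some $m$ and all large
$i$. Since $4-x=4\sin^2(\alpha_i/2)$ and
$|\tr\lambda_j|\ge2\sinh(\LL_{M_i}(\Sigma_j)/2)$, we obtain
$\LL_{M_i}(\Sigma)\le C+C|\log(2\pi-\alpha_i)|$. This proves \eqref{small}.
\end{proof}

\section{Applications}

\subsection{Manifolds which are not graph manifolds}

When $M$ is hyperbolic, a lower bound for the volume of its cone structures is
due to Storm \cite{Sto}. Such a bound does not by itself prevent $\Sigma$ from
becoming dense. The following corollary does.

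\begin{corollary}\label{thick}
If $M$ is not a graph manifold, there is $r=r(M,\Sigma)>0$ such that every
hyperbolic cone-manifold of type $(M,\Sigma)$ contains an embedded hyperbolic
ball of radius $r$ disjoint from $\Sigma$.
\end{corollary}

\begin{proof}
Otherwise some sequence collapses, contrary to Theorem \ref{main}.
\end{proof}

\subsection{A rigid pentagram}

From now on $M=\HH/\Gamma$ is closed, orientable and hyperbolic. Let $a$ be a
shortest closed geodesic; it is simple. Fix a lift $\tilde a$, and $R>0$ such
that $B_M(a,R)$ is an embedded tube. Unless another metric is named, distances
and neighborhoods are hyperbolic. The first lemma is a nested ball construction
of the kind introduced by Schmidt \cite{Sch}.

\begin{lemma}\label{avoid}
Given finitely many lines $\ell_j$ in $\HH$, there are
$g\in PSL_2(\mathbb{C})$, arbitrarily close to the identity, such that every
$g\ell_j$ is at positive distance from $\Gamma\tilde a$.
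\end{lemma}

\begin{proof}
Use the coefficients of $g(z)=(Az+B)/(Dz+1)$ as coordinates in $\mathbb{R}^6$
near the identity. For a lift $b$ of $a$, let $H_{j,b}$ be the set of $g$ for
which the endpoints of $g\ell_j$ and $b$ lie on a circle. It is the zero set of a
nonzero real polynomial of degree at most $4$. By \cite{Won}, its
$\rho$-neighborhood occupies a proportion at most $C\rho/r$ of any ball of radius
$r\ge\rho$. Parametrize the $\ell_j$ by arclength. We use two elementary facts.

First, $d(g\ell_j(s),g'\ell_j(s))\le Ce^{|s|}|g-g'|$. Second, if
$u=d(g\ell_j(s),b)$ is small, then $g$ lies within $Cue^{-|s|}$ of $H_{j,b}$. To
see the latter for $s\ge0$, take $\ell_j(s)=(0,e^{-s})$ in the upper half-space.
A horizontal translation of size at most $Cue^{-s}$ makes $\ell_j$ meet
$g^{-1}b$. The case $s\le0$ is symmetric.

Fix a large $T$, then $r_0$ with $Cr_0e^T\le1$, and put $r_n=r_0e^{-nT}$. We
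construct nested closed balls $B_n$ of radius $r_n$, with $B_0$ centered at the
identity. Suppose $B_n$ is given. Consider the pairs $(j,b)$ such that
$d(g\ell_j(s),b)\le1$ for some $g\in B_n$ and some $|s|\in[nT,(n+1)T]$. By the
first fact there are at most $CT$ of them. The $2r_{n+1}$-neighborhoods of the
corresponding sets $H_{j,b}$ occupy a proportion at most $CTe^{-T}<1$ of the
concentric ball of radius $r_n/2$. So we can choose $B_{n+1}\subset B_n$ at
distance at least $r_{n+1}$ from all these sets. For $g\in\bigcap B_n$, the
second fact gives $d(g\ell_j,\Gamma\tilde a)\ge r_0e^{-T}/C$.
\end{proof}

Take a plane $P$ which crosses $\tilde a$ obliquely, that is, transversally but
not orthogonally. In $P$ draw a small regular pentagram centered at
$P\cap\tilde a$, and extend its sides to lines $\ell_j$, $j\in\mathbb{Z}/5$,
numbered along the inner pentagon. Move the figure slightly by Lemma \ref{avoid}.
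We obtain the following configuration, which is fixed from now on:
\begin{itemize}
\item $P$ crosses $\tilde a$ obliquely, inside the inner pentagon;
\item any two of the lines $\ell_j\subset P$ cross, and the triangle $T_j$
bounded by $\ell_{j-1},\ell_j,\ell_{j+1}$ lies in $B(\tilde a,R)-\tilde a$;
\item $d(\ell_j,\Gamma\tilde a)\ge\eta$ for some $\eta>0$ and all $j$.
\end{itemize}

\begin{proposition}\label{rigid}
Let $d_k$ be Alexandrov metrics on $M$ which converge uniformly to the hyperbolic
metric and are hyperbolic outside $B_M(a,\kappa_k)$, where $\kappa_k\to0$. Lift
them to $\HH$. Suppose that there are complete $d_k$-geodesics $\ell_j^k$, at
Hausdorff distance at most $\kappa_k$ from $\ell_j$, any two of which meet. Then
$d_k$ is hyperbolic everywhere for large $k$.
\end{proposition}

\begin{proof}
Let $V$ be the universal cover of $B(\tilde a,R)-\tilde a$. On any compact subset
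of $V$, a developing map $D_k$ of $d_k$ is defined for large $k$. It preserves
distances on small balls of uniform size. So we can normalize the $D_k$ to
converge, uniformly on compact sets, to the projection $V\to\HH$. Let $m_k$ and
$\lambda_k$ be the holonomies of a meridian and a longitude of $a$. They commute,
$m_k\to1$, and $\lambda_k$ is loxodromic with axis $A_k\to\tilde a$.

\medskip\noindent\textbf{Claim 1.} \textit{$m_k=1$ for large $k$.}

\medskip\noindent\textbf{Proof of Claim 1.} Lift $T_1,\ldots,T_5,T_1$ to a chain
of six triangles in $V$, consecutive ones sharing a vertex. The last is the image
of the first under the meridian. Near each triangle, three of the geodesics
$\ell_j^k$ meet pairwise in three distinct points. Their images under $D_k$
therefore span a plane. The planes of two consecutive triangles contain the same
two crossing segments, so they coincide. We get a single plane $P_k$, with
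$m_kP_k=P_k$ and $P_k\to P$. For large $k$, the axis $A_k$ crosses $P_k$
obliquely. Now $m_k$ fixes the ends of $A_k$ and the point $A_k\cap P_k$, so it
is a rotation about $A_k$. A rotation which preserves an oblique plane is
trivial.\hfill$\diamond$

\medskip
Thus $D_k$ is single valued on compact subsets of $B(\tilde a,R)-\tilde a$ and
converges to the inclusion. Fix $x\in\tilde a$. In the plane orthogonal to
$\tilde a$ at $x$, take a small triangle $pq_1q_2$ with $x$ in its interior. Let
$q$ be the point where the ray from $p$ through $x$ meets $[q_1,q_2]$.

\medskip\noindent\textbf{Claim 2.} \textit{There is $s>0$ such that, for large
$k$ and all $p'\in B(p,s)$ and $q'\in B(q,s)$, we have
$d_k(p',q')=d(D_kp',D_kq')$.}

\medskip\noindent\textbf{Proof of Claim 2.} The equality holds for two points
whose hyperbolic segment stays in a fixed compact subset of
$B(\tilde a,R)-\tilde a$. Indeed a $d_k$-minimizer between them stays near that
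segment, and develops onto a geodesic. Take a $d_k$-geodesic $e$ through $q'$
close to $[q_1,q_2]$, and put
\[
u(t)=\cosh d_k(p',e(t))-\cosh d(D_kp',D_ke(t)).
\]
If $s$ is small, $u$ vanishes near both ends, by what we just said. By (F3),
$u-u''$ is a nonnegative measure. Integration by parts shows that its integral
against $\cosh t$ is zero. Hence $u''=u$, and $u=0$.\hfill$\diamond$

\medskip
Let $z\in B(x,s')$, where $s'$ is small and $k$ is large. A $d_k$-minimizer from
$p$ to $z$ starts in a direction $v$ close to that of $[p,x]$. The ray from
$D_kp$ in the corresponding direction passes through $D_kq_z$ for some
$q_z\in B(q,s)$. By Claim 2, $d_k(\cdot,q_z)$ decreases at unit rate along $v$
near $p$. So a minimizer from $p$ to $q_z$ starts along $v$. Since geodesics do
not branch, it passes through $z$.

For two such points $z,z'$, the three $d_k$-distances between $p,q_z,q_{z'}$
equal those between their images under $D_k$. So the angle at $p$ between the two
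minimizers equals the comparison angle of $(p;q_z,q_{z'})$. By monotonicity it
also equals the comparison angle of $(p;z,z')$. Therefore polar coordinates at
$p$ embed $(B(x,s'),d_k)$ isometrically in $\HH$, with open image by invariance
of domain. The projections of finitely many such balls cover $B_M(a,\kappa_k)$
for large $k$.
\end{proof}

\subsection{Choice of the geodesics}

Luo and Markovi\'c \cite{LM} proved that most closed geodesics of $M$ are simple;
see also \cite{HY}. We need simple geodesics of a very atypical shape, which we
also find by a random choice. We use the following case of a theorem of Becker
and Breuillard \cite[Theorem 1.3]{BB}. Regard $SL_2(\mathbb{C})$ as a real
algebraic group. Let $x_1,x_2,\ldots$ be independent and uniformly distributed on
a finite set which contains $1$ and generates a Zariski dense subgroup. Then
there are $C,c>0$ such that
\begin{equation}\label{anti}
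\mathbb{P}\big(Q(x_1\cdots x_N)=0\big)\le Ce^{-cN}
\end{equation}
for every real polynomial $Q$ of degree at most $4$ which does not vanish
identically on the group.

\begin{lemma}\label{simple}
Let $O_1,\ldots,O_m$ be nonempty open subsets of the unit tangent bundle of $M$,
and let $0<r<1$. There is a simple closed geodesic which has a tangent vector in
each $O_j$, and which has a proportion less than $r$ of its length outside
$B_M(a,r)$.
\end{lemma}

\begin{proof}
Measures on closed orbits are weakly dense among the invariant probability
measures of the geodesic flow \cite{Sig}. Approximate the combination of the
measure on $a$ and the Liouville measure with weights $1-r/2$ and $r/2$. This
gives a closed geodesic $b$ with the required properties, except perhaps
simplicity.

Choose free generators $S$ of a Schottky subgroup of $\Gamma$ whose limit set
does not lie in a circle, with one generator $w$ representing a multiple of $b$.
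Lifted to $SL_2(\mathbb{C})$, this subgroup is Zariski dense. Consider
\[
\gamma=w^{KN}x_1\cdots x_{3N},
\]
where the $x_i$ are independent and uniform on $S\cup\{1\}$. Regard $\gamma$ as a
cyclic word of length $L=(K+3)N$. Let $p_i$, $i\in\mathbb{Z}$, be its prefixes,
with $p_{i+L}=\gamma p_i$, and fix $o\in\HH$. Positive words are reduced. Hence
the set of points $p_io$ is at Hausdorff distance at most $R_0$ from the axis $A$
of $\gamma$, where $R_0$ depends only on $S$ and $o$. The closed geodesic of
$\gamma$ thus follows $b$ closely except for a proportion $O(1/K)$ of its length.
Fix $K$ large. For all large $N$, this geodesic has the two required properties,
whatever the $x_i$ are.

Suppose that it is not simple. Then $A$ meets $cA\ne A$ for some $c\in\Gamma$. So
there are $i,j$ such that $e=p_i^{-1}cp_j$ belongs to the finite set $E$ of
elements of $\Gamma$ moving $o$ by at most $2R_0$. Multiplying $c$ by powers of
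$\gamma$, we may change $i$ and $j$ by multiples of $L$. The positions $i,j$ cut
the cyclic word into two arcs. Divide $x_1\cdots x_{3N}$ into three blocks of
length $N$; one block $h$ lies in a single arc. Exchanging $i$ and $j$ if
necessary, we may assume that the other arc is the subword $g=p_i^{-1}p_j$. The
cyclic permutation $p_i^{-1}\gamma p_i$ has the form $uhv$, and its axis meets
its own image under $c'=p_i^{-1}cp_i=eg^{-1}\ne1$. The elements $u,v,c'$ depend
only on $i,j,e$ and the letters outside $h$.

Let $y_0$ denote the traceless part of a loxodromic $y$. The hyperbolic cosine of
the complex distance between the axes of $y$ and $c'yc'^{-1}$ is
$\tr(y_0c'y_0c'^{-1})/\tr(y_0^2)$. It is real when the axes meet. It is a
nonconstant holomorphic function of $y$, so its reality is a nontrivial real
polynomial condition of degree $4$. Condition on the letters outside $h$ and
apply \eqref{anti}. The probability that our geodesic is not simple is at most
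$3L^2|E|Ce^{-cN}$, which is less than $1$ for large $N$.
\end{proof}

\begin{remark}
Chinburg and Reid \cite{CR} constructed closed hyperbolic $3$-manifolds in which
every closed geodesic is simple. For these, the first paragraph of the proof
suffices. So the negative answer to Question \ref{question} does not depend on
\cite{BB}.
\end{remark}

Call the two open half-spaces bounded by $P$ \textit{upper} and \textit{lower}.
The lines whose two endpoints lie on a given side of $\partial P$ form an open
set which accumulates at each $\ell_j$. By Lemma \ref{simple}, there are simple
closed geodesics $\Sigma^n$, of length $L_n$, such that:
\begin{enumerate}
\item[(G1)] the length of $\Sigma^n-B_M(a,1/n)$ is at most $L_n/n$;
\item[(G2)] for each $j$, $\Sigma^n$ has a lift $\ell_{j,n}^+$ in the upper
half-space and a lift $\ell_{j,n}^-$ in the lower one, both converging to
$\ell_j$.
\end{enumerate}
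Since $\ell_j$ stays away from $\Gamma\tilde a$, these properties imply
$L_n\to\infty$.

\subsection{Proof of Theorem \ref{negative}}

Fix $0<\kappa<\min\{1/4,\eta/100\}$, and take $\kappa'\le\kappa$ as in Lemma
\ref{shadow}. Let $X$ be a cone-manifold of type $(M,\Sigma^n)$ and angle
$\alpha$, identified with $M$ as a topological pair. Let $h:X\to M$ be a
homeomorphism of distortion at most $\kappa'$. By (F2), one exists as soon as
$d_{HG}(X,M)$ is smaller than a constant independent of $n$. By Mostow rigidity,
after composing with an isometry of $M$ we may assume that $h$ is homotopic to
the identity.

Its lift $\tilde h$ is then at bounded distance from the identity of $\HH$. So,
for each lift $\ell$ of $\Sigma^n$, the line which Lemma \ref{shadow} associates
with $\tilde h(\ell)$ is $\ell$ itself. Writing $L'=\LL_X(\Sigma^n)$, we have
$\sigma(s+L')=\sigma(s)+L_n$. Hence \eqref{track} and Lemma \ref{mass} give
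\begin{equation}\label{control}
L_n/2\le L'\le2L_n,\qquad\omega_X(X)=(2\pi-\alpha)L'\le C(M).
\end{equation}

\begin{proposition}\label{gap}
For every sufficiently small $t>0$ there is $n(t)$ such that, for $n\ge n(t)$, no
hyperbolic cone-manifold $X$ of type $(M,\Sigma^n)$ satisfies $d_{HG}(X,M)=t$.
\end{proposition}

\begin{proof}
Let $t$ be small in terms of $\kappa$, and suppose that such cone-manifolds $X_n$
exist for infinitely many $n$. A subsequence converges to a space $Z$ with
$d_{HG}(Z,M)=t$. As $t$ is small, $Z$ has dimension $3$ and all its points are
strained. By (F2) there are a homeomorphism $Z\to M$ of distortion at most
$\kappa'/2$ and homeomorphisms $X_n\to Z$ of distortion tending to zero. Let
$h_n:X_n\to M$ be the compositions. The isometry group of $M$ is finite. So,
passing to a subsequence and modifying $Z\to M$ by an isometry, we may assume
that every $h_n$ is homotopic to the identity. Use the map $Z\to M$ to regard
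$d_Z$ as a metric on $M$, and lift it to $\HH$.

\medskip\noindent\textbf{Claim 1.} \textit{The metric $d_Z$ is hyperbolic outside
$B_M(a,4\kappa)$.}

\medskip\noindent\textbf{Proof of Claim 1.} Let $E_n$ be the set of points of the
singular circle of $X_n$ which $h_n$ sends outside $B_M(a,3\kappa)$. Choose a
maximal subset of $E_n$ which is $1$-separated along the circle. If it has $m$
points, then $E_n$ has length at most $2m$. By \eqref{track}, the projections of
these points are $1/2$-separated along $\Sigma^n$ and lie outside
$B_M(a,2\kappa)$. The arcs of radius $\kappa$ about them are disjoint and miss
$B_M(a,\kappa)$. For $n>1/\kappa$, (G1) gives $2\kappa m\le L_n/n$. By
\eqref{control}, $\omega_{X_n}(E_n)\le C/(\kappa n)\to0$. Now apply Lemma
\ref{erase}.\hfill$\diamond$

\medskip\noindent\textbf{Claim 2.} \textit{Along a subsequence, the curves
$\tilde h_n(\ell_{j,n}^+)$ and $\tilde h_n(\ell_{j,n}^-)$ converge to the same
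complete $d_Z$-geodesic $\ell_j'$, at Hausdorff distance at most $\kappa$ from
$\ell_j$.}

\medskip\noindent\textbf{Proof of Claim 2.} By (G2), \eqref{track} and (F3), they
subconverge to two quasi-geodesics, each at Hausdorff distance at most $\kappa$
from $\ell_j$. By Claim 1, $d_Z$ is hyperbolic on the simply connected set
$B(\ell_j,\eta/2)$. So both curves are geodesics. They develop onto two lines of
$\HH$ at bounded distance from each other, hence onto the same line. Near the
curves, the developing map preserves distances smaller than $\eta/10$. Therefore
the curves coincide.\hfill$\diamond$

\medskip\noindent\textbf{Claim 3.} \textit{Any two of the geodesics $\ell_j'$
meet.}

\medskip\noindent\textbf{Proof of Claim 3.} Work in the ball model in
$\mathbb{R}^3$, and fix $i\ne j$. Choose two disjoint arcs outside the open ball,
joining the endpoints of $\ell_i$ and those of $\ell_j$ respectively. Consider
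two disjoint proper arcs in the ball whose endpoints are near those of $\ell_i$
and $\ell_j$. Closing them up with the chosen arcs and with short arcs on the
sphere, we obtain a linking number.

For large $n$, the pairs $(\ell_{i,n}^+,\ell_{j,n}^-)$ and
$(\ell_{i,n}^-,\ell_{j,n}^+)$ differ by one crossing change, near
$\ell_i\cap\ell_j$. Their linking numbers therefore differ by $1$. The map
$\tilde h_n$, extended by the identity outside the open ball, is an orientation
preserving homeomorphism of $\mathbb{R}^3$. So the linking numbers of the two
image pairs also differ by $1$. By Claim 2 and \eqref{track}, both image pairs
converge to $(\ell_i',\ell_j')$, uniformly in the closed ball. If $\ell_i'$ and
$\ell_j'$ were disjoint, both linking numbers would eventually equal that of the
limit pair. This is a contradiction.\hfill$\diamond$

\medskip
Suppose now that the proposition fails for a sequence $t_k\to0$. We may let
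$\kappa$ tend to zero with $t_k$. The three claims then give metrics $d_k$ on $M$
which satisfy the hypotheses of Proposition \ref{rigid}. So $d_k$ is hyperbolic
for large $k$, and $(M,d_k)$ is isometric to $M$ by Mostow rigidity. This
contradicts $d_{HG}((M,d_k),M)=t_k>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Fix $t<\varepsilon$ small enough for Proposition \ref{gap} and for
\eqref{control}. Let $n\ge n(t)$, and let $M_\alpha$, $\alpha\in(\theta,2\pi]$,
be a deformation along $\Sigma^n$. The function $d_{HG}(M_\alpha,M)$ is
continuous, vanishes at $2\pi$, and omits the value $t$. So it is always less
than $t$. By \eqref{control}, $\LL_{M_\alpha}(\Sigma^n)\le2L_n$ and
$2\pi-\theta\le2C(M)/L_n$. Since $L_n\to\infty$, the geodesics $\Sigma^n$ with
$n$ large have all the required properties.
\end{proof}

\end{document}
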